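\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\Gm}{\Gamma}
\newcommand{\gm}{\gamma}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Tr}{\operatorname{Trans}}
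\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}

\title{Endoscopic decomposition of discrete series with monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split reductive group over a $p$-adic field, with $p$ arbitrary. We start from a stable combination of supercuspidal characters of a Levi subgroup $M$ which has a generic constituent. We construct the stable characters predicted for the discrete parameters with monodromy lying above it, and prove character identities for the endoscopic groups containing $M$. This gives an explicit endoscopic decomposition for the discrete series with this supercuspidal support. No local Langlands correspondence is assumed.

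As an application, we reduce Shahidi's generic packet conjecture, for every quasi-split $G$, to characters without monodromy.
\end{abstract}
\maketitle

\tableofcontents

\section*{Formulation of results}

\begin{Emp}
{\bf Notation.}
(a) Throughout, $F$ is a finite extension of $\mathbb{Q}_p$ with absolute Galois group $\Gm$, and $G$ is a quasi-split connected reductive group over $F$ with complex dual group $\wh{G}$. We make no assumption on $p$ or on the ramification of $G$. Representations are smooth and complex. We call an irreducible representation {\em generic} if it is generic for some Whittaker datum.

\smallskip

(b) An irreducible representation and its character are denoted by the same letter. A {\em virtual character} is a finite sum $f=\sum_{\pi}[f:\pi]\,\pi$ with complex coefficients, and its {\em constituents} are the $\pi$ with $[f:\pi]\neq0$. We call $f$ {\em positive} if $f\ne0$ and all $[f:\pi]\geq 0$. We call $f$ {\em stable} if it is constant on strongly regular stable conjugacy classes.

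\smallskip

(c) We write $\Theta_{\el}(G)$ for the span of Arthur's elliptic tempered characters \cite{Ar1}. This space contains the discrete series and carries the elliptic inner product $\lan\cdot,\cdot\ran$. The orthogonal projection onto its stable part is denoted by $\st$.

\smallskip

(d) Fix a Levi subgroup $M\subseteq G$. Let $A_M$ be its maximal split central torus, let $W(M)=N_{G(F)}(M)/M(F)$, and let $\cP(M)$ be the set of parabolic subgroups with Levi factor $M$. We write $\Ind_P$ and $r_P$ for the normalized induction and Jacquet functors.
\end{Emp}

\begin{Emp}
{\bf The problem.}
(a) Kazhdan and Varshavsky \cite{KV}, extending work of Fu \cite{Fu}, decomposed the characters in an elliptic Fargues--Scholze $L$-packet \cite{FS} according to endoscopic data. Such packets consist of supercuspidal representations, and their parameters have no monodromy.

\smallskip

(b) A general discrete parameter should be a pair $(\varphi,N)$, where $\varphi$ is an elliptic parameter of a Levi subgroup and $N$ is nilpotent. The conjectures of Langlands and Shelstad ask for discrete series $\pi_{\rho}$, indexed by the irreducible representations $\rho$ of the centralizer of $(\varphi,N)$ modulo the center. The sum $\sum\dim\rho\cdot\pi_{\rho}$ should be stable, and $\sum\tr\rho(z)\,\pi_{\rho}$ should be the transfer of the analogous stable sum on an endoscopic group. Shahidi \cite[Conjecture~9.4]{Sh} asks for a generic member. Our aim is to carry out the passage from $\varphi$ to $(\varphi,N)$. We replace $\varphi$ by a stable character of $M$, and recover its connected centralizer from reducibility points.
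\end{Emp}

\begin{Emp}\label{E:groupC}
{\bf The group $C$.}
(a) Consider the torus $\bT:=Z(\wh{M})^{\Gm}/Z(\wh{G})^{\Gm}$ and the set $\Sigma$ of its non-zero weights on $\Lie\wh{G}$. Elements $\la$ of $\fa:=X_*(\bT)\otimes\mathbb{R}$ correspond to the characters $\chi_{\la}:M(F)\to\mathbb{R}_{>0}$ which are trivial on $A_G(F)$. An irreducible supercuspidal representation of $M(F)$ which is unitary on $A_G(F)$ has a unique expression $\si=\si_0\otimes\chi_{\nu}$ with $\si_0$ unitary. We call $\nu\in\fa$ its {\em exponent}.

\smallskip

(b) Every $s\in\bT$ defines an endoscopic group $H_s$ of $G$ which has $M$ as a Levi subgroup. We say that $\si$ has {\em type} $R\subseteq\Sigma$ if the hyperplanes $\al(\la)=1$, $\al\in R$, describe the rank one reducibility of the twists $\si_0\otimes\chi_{\la}$, both in $G$ and in these endoscopic groups. The precise definition is in Section~\ref{E:types}.

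\smallskip

(c) Proposition~\ref{P:types} gives three facts. Every generic $\si$ has a type. A type $R$ is the root system of a connected reductive group $C$ with maximal torus $\bT$, whose Weyl group $W(R)\subseteq W(M)$ fixes $\si_0$. Finally, in any stable combination of supercuspidal characters, the terms of a given type and exponent form a stable combination.
\end{Emp}

\begin{Emp}\label{E:springer}
{\bf Springer fibers.} Fix a type $R$ and an exponent $\nu$, and set $\fc:=\Lie C$.

\smallskip

(a) We call $\nu$ {\em neutral} if $\fc$ contains an $\mathfrak{sl}_2$-triple $(N,2\nu,N^-)$, possibly zero. We call $\nu$ {\em distinguished} if in addition the centralizer $S$ of this triple in $C$ is finite. Let $C_{\nu}\supseteq S$ be the centralizer of $\nu$ in $C$, and let $W_{\nu}$ be its Weyl group.

\smallskip

(b) Let $\nu$ be distinguished. Each $P\in\cP(M)$ defines a positive system $R_P\subseteq R$, hence a Borel subalgebra $\fb_P\subseteq\fc$. The group $S$ acts on the projective variety
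\[
\cB(P):=\{\fb\in C_{\nu}\cdot\fb_P\,|\,N\in\fb\}.
\]
Let $e(P,z)$ be the Euler characteristic of the fixed locus of $z\in S$, and write
\[
e(P,z)=\sum_{\rho\in\Irr(S)}m_{\rho}(P)\tr\rho(z).
\]
We say that $\rho$ is of {\em Springer type} if the function $m_{\rho}$ on $\cP(M)$ is non-zero.
\end{Emp}

\begin{Emp}\label{E:ds}
{\bf Discrete series.} Let $\si$ have type $R$ and exponent $\nu$. The following statements come from the theory of Hecke algebras (see Proposition~\ref{P:hecke}).

\smallskip

(a) The pair $(M,\si)$ is the supercuspidal support of a discrete series of $G(F)$ if and only if $\nu$ is distinguished.

\smallskip

(b) In this case there are unique sums of discrete series $\Pi_{\rho}(\si)$, indexed by the $\rho$ of Springer type, such that
\[
\sum_{\pi\text{ discrete}}[r_P\pi:\si]\,\pi=\sum_{\rho}m_{\rho}(P)\,\Pi_{\rho}(\si)\quad\text{for all }P\in\cP(M).
\]
If the stabilizer $W_{\si}\subseteq W(M)$ of $\si$ equals $W_{\nu}$, then the $\Pi_{\rho}(\si)$ are irreducible and distinct, and they are all the discrete series supported on $\si$.
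\end{Emp}

\begin{Thm}\label{T:main}
Let $\xi=\sum_{\si}\xi_{\si}\si$ be a non-zero stable combination of supercuspidal characters of $M(F)$, all of type $R$ and of distinguished exponent $\nu$. Then there are elements $\Pi_{\rho}(\xi)\in\Theta_{\el}(G)$, indexed by all $\rho\in\Irr(S)$, such that the sums
\[
\Theta^G_z(\xi):=\sum_{\rho\in\Irr(S)}\tr\rho(z)\,\Pi_{\rho}(\xi),\qquad z\in S,
\]
have the following properties.

\smallskip

{\rm(a)} The virtual character $\Theta^G_1(\xi)$ is stable. If $z\in S$ is $C_{\nu}$-conjugate to $s\in\bT$, then $H_s$ is elliptic, $\nu$ is distinguished for $H_s$, and $\Theta^G_z(\xi)$ is the endoscopic transfer of $\Theta_1^{H_s}(\xi)$.

\smallskip

{\rm(b)} If $\rho$ is of Springer type, then $\Pi_{\rho}(\xi)=\sum_{\si}\xi_{\si}\Pi_{\rho}(\si)$.

\smallskip

{\rm(c)} For $P\in\cP(M)$, on the elliptic elements of $M(F)$ we have
\[
r_P\,\Theta^G_z(\xi)=\frac{1}{|W_{\nu}|}\sum_{w\in W(M)}e(w^{-1}P,z)\,w\xi.
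\]

{\rm(d)} For every stable $f\in\Theta_{\el}(G)$ and every $P\in\cP(M)$, we have
\[
\lan r_Pf,\xi\ran=\frac{e(P,1)}{|S|}\,\lan f,\Theta^G_1(\xi)\ran.
\]

{\rm(e)} If $\lan w\xi,\xi\ran=0$ for all $w\in W(M)\smallsetminus W_{\nu}$, then the $\Pi_{\rho}(\xi)$ are pairwise orthogonal and have the same norm as $\xi$.
\end{Thm}

Fourier inversion on $S$ turns part~(a) into the full endoscopic decomposition of each $\Pi_{\rho}(\xi)$. Part~(d) is a uniqueness statement, and it has the following consequence for individual representations.

\begin{Cor}\label{C:main}
Let $\si$ be a generic supercuspidal representation of $M(F)$ which supports a discrete series of $G(F)$. Assume that all constituents of $\st(\si)$ are supercuspidal. Then for every $\rho$ of Springer type,
\[
\st(\Pi_{\rho}(\si))=\dim\rho\cdot\st(\Pi_1(\si))\neq0.
\]
If $W_{\si}=W_{\nu}$, then $\Pi_1(\si)$ is generic, and $[f:\Pi_{\rho}(\si)]=\dim\rho\cdot[f:\Pi_1(\si)]$ for every stable $f\in\Theta_{\el}(G)$.
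\end{Cor}

\begin{Emp}
{\bf Examples.}
(a) The assumption on $\st(\si)$ holds whenever the Fargues--Scholze parameter of $\si$ is elliptic. Indeed, \cite[Theorem~0.6]{KV} then shows that all constituents of $\st(\si)$ have this parameter.

\smallskip

(b) If $M^{\mathrm{ad}}$ is a product of groups $PGL_n$, for instance if $M$ is a torus, then every $\si$ is generic and $\st(\si)$ is the average of its $M^{\mathrm{ad}}(F)$-conjugates. So the corollary applies to all discrete series supported on such an $M$.

\smallskip

(c) Suppose that $\si$ is stable, $W_{\si}=W_{\nu}$, $C=G_2$, and $N$ is subregular, so that $S=S_3$. There are two discrete series $\pi_1,\pi_2$ supported on $\si$. The theorem produces a unit vector $\pi'$, orthogonal to both, such that $\pi_1+2\pi_2+\pi'$ is stable, while $\pi_1-\pi'$ and $\pi_1-\pi_2+\pi'$ are transfers from proper endoscopic groups.
\end{Emp}

We say that a virtual character {\em has no monodromy} if each of its constituents has unitary supercuspidal support.

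\begin{Thm}\label{T:generic}
Assume that for every Levi subgroup $L\subseteq G$, every stable positive virtual character of $L(F)$ with no monodromy has a generic constituent. Then every stable positive combination $f$ of discrete series of $G(F)$ has a generic constituent for each Whittaker datum. If some constituent of $f$ is not supercuspidal, the assumption is needed only for $L\neq G$.
\end{Thm}

\begin{Emp}
{\bf Shahidi's conjecture.} The generic packet conjecture presupposes stable packets. Suppose then that the discrete series of the Levi subgroups of $G$ are partitioned into finite packets, compatibly with conjugation, and that each packet is the set of constituents of a stable positive character. Suppose also that on each Levi subgroup, the inductions of these characters span the stable tempered virtual characters. Inductions from non-conjugate packets are disjoint. Hence a stable positive character with no monodromy contains the induction of a packet of supercuspidal representations. By Theorem~\ref{T:generic} and \cite{Ro}, the conjecture for all tempered packets follows from its case of {\em supercuspidal} packets.
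\end{Emp}

\begin{Emp}
{\bf What is not proved.} We do not prove the assumption of Theorem~\ref{T:generic}. For $\rho$ not of Springer type, we construct $\Pi_{\rho}(\xi)$ only as a virtual character. Our group $S$ is the part of the expected centralizer of $(\varphi,N)$ which lies in the connected centralizer of $\varphi$. The other elements give endoscopic groups not containing $M$, and we do not treat them.
\end{Emp}

\begin{Emp}
{\bf Earlier work.}
(a) Stability and character identities for packets with monodromy are known for classical groups by twisted endoscopy \cite{Ar4,Mo}, and for $G_2$ by work of Takanashi \cite{Ta}. Stability in the unipotent case for $SO(2n+1)$ goes back to \cite{MW1}. For general groups, the results of \cite{FKS,Fu,KV} concern parameters without monodromy. The generic packet conjecture for classical groups is deduced from twisted endoscopy in \cite{Ko,Va}. The groups $H_s$ are the only endoscopic groups that we use, and no explicit construction of representations enters.

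\smallskip

(b) We borrow three ideas. Studying packets through the Jacquet modules of stable characters is the method of M\oe glin \cite{Mo}. The sum over $s\in\bT$ and its coefficients are those by which Arthur stabilizes objects attached to a Levi subgroup \cite{Ar3}. The varieties $\cB(P)$ come from \cite{KL}, and Reeder \cite{Re} used them to study unipotent packets.
\end{Emp}

\begin{Emp}
{\bf Outline of the argument.} The linear form $f\mapsto\lan r_Pf,\xi\ran$ on $\Theta_{\el}(G)$ is represented by a vector $x_P$. Because $\xi$ is stable, only the groups $H_s$ contribute to the endoscopic decomposition of $x_P$. Their contributions for $s\neq1$ are known by induction. The Jacquet modules of $x_P$ itself can be computed in a Hecke algebra, where they are given by the numbers $|S|^{-1}\sum_{z\in S}e(P,z)e(P',z)$. The terms with $z\neq1$ match the proper endoscopic contributions exactly. What remains for the stable part is the matrix $|S|^{-1}e(P,1)e(P',1)$, which has rank one.
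\end{Emp}

\begin{Emp}
{\bf Plan of the paper.} Section~1 collects what we need about transfer and defines types. In Section~2 we deduce Theorem~\ref{T:main} and Corollary~\ref{C:main} from Propositions~\ref{P:stab}, \ref{P:types} and \ref{P:hecke}. These are proved in Sections~3, 4 and 5. Theorem~\ref{T:generic} is proved in Section~6.
\end{Emp}

\section{Elliptic characters and transfer}

\begin{Emp}\label{E:pairing}
{\bf The elliptic pairing.}
(a) Let $G(F)^{\el}$ be the set of strongly regular elliptic elements. If $A_G(F)$ acts on virtual characters $f,f'$ by the same unitary character, set
\[
\lan f,f'\ran:=\sum_{T}\frac{1}{|N_{G(F)}(T)/T(F)|}\int_{T(F)/A_G(F)}|D_G(t)|\,f(t)\ov{f'(t)}\,dt.
\]
Here $T$ runs over the conjugacy classes of elliptic maximal tori, $D_G$ is the Weyl discriminant, and the measures have total mass one. We declare distinct characters of $A_G(F)$ to be orthogonal. We extend the pairing and the projection $\st$ to non-unitary central characters by twisting.

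\smallskip

(b) By \cite[\S6]{Ar1}, the pairing is positive definite on $\Theta_{\el}(G)$. This space has an orthogonal basis which contains the discrete series, and each basis element has constituents with a single supercuspidal support. We have $\lan f,\pi\ran=[f:\pi]$ if $f\in\Theta_{\el}(G)$ and $\pi$ is a discrete series. The same holds for arbitrary $f$ if $\pi$ is supercuspidal \cite{Ka}.

\smallskip

(c) By \cite{Ar2} (see also \cite[Proposition~6.2]{KV}), an element of $\Theta_{\el}(G)$ is stable once its restriction to $G(F)^{\el}$ is stable. On $G(F)^{\el}$, the operator $\st$ is the average over the conjugacy classes in a stable class.
\end{Emp}

\begin{Emp}\label{E:transfer}
{\bf Transfer.}
(a) Inflation to a $z$-extension of $G$ preserves stability, pairings and Jacquet modules, and does not change $\bT$. So when we speak of transfer to a group, we first replace it by a fixed $z$-extension with simply connected derived group. Then all its endoscopic data admit $L$-embeddings.

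\smallskip

(b) An endoscopic datum is a pair $\cE=(s,\cH)$. Here $s\in\wh{G}$ is semisimple, and $\cH\subseteq{}^LG$ centralizes $s$ and is a split extension of $W_F$ by $\wh{H}:=Z_{\wh{G}}(s)^0$. Let $H$ be the corresponding quasi-split group. Choose a bounded $L$-isomorphism ${}^LH\simeq\cH$ and a transfer factor $\Delta$ of absolute value one \cite{LS}, with the term $\Delta_{IV}$ omitted. The transfer of a stable virtual character $f$ of $H(F)$ is the function defined by
\[
|D_G(\gm)|^{1/2}\,\Tr_{\cE}(f)(\gm)=\sum_{\delta}\Delta(\delta,\gm)\,|D_H(\delta)|^{1/2}f(\delta),
\]
where $\delta$ runs over the stable classes matching $\gm$. The datum is {\em elliptic} if $n(\cE):=|Z(\wh{H})^{\Gm}/Z(\wh{G})^{\Gm}|$ is finite.

\smallskip

(c) Let $\Isom(\cE',\cE)$ be the set of $g\in\wh{G}/\wh{H}'$ with $g\cH'g^{-1}=\cH$ and $gs'g^{-1}\in sZ(\wh{G})$. Such a $g$ gives an isomorphism $H'\simeq H$, under which the two transfer factors differ by a constant times a unitary character. Transporting and multiplying by this ratio, we get an isometry $g_*$ on stable virtual characters with $\Tr_{\cE}\circ g_*=\Tr_{\cE'}$.

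\smallskip

(d) We use Arthur's theorem on elliptic transfer \cite[Proposition~3.5 and Theorems~6.1, 6.2]{Ar2} (see also \cite[Chapter~XI]{MW2}) in the following form. For elliptic $\cE$, the map $\Tr_{\cE}$ sends the stable part of $\Theta_{\el}(H)$ to $\Theta_{\el}(G)$. It has an adjoint $\Tr^*_{\cE}$, and
\begin{equation}\label{Eq:ar1}
\sum_{\cE}\frac{1}{n(\cE)\,|\Isom(\cE,\cE)|}\Tr_{\cE}\circ\Tr_{\cE}^*=\mathrm{Id},
\end{equation}
\begin{equation}\label{Eq:ar2}
\Tr_{\cE}^*\circ\Tr_{\cE'}=n(\cE)\sum_{g\in\Isom(\cE',\cE)}g_*.
\end{equation}
The first sum runs over the isomorphism classes of elliptic data. Its term for the trivial datum is $\st$.
\end{Emp}

\begin{Emp}\label{E:jacquet}
{\bf Jacquet modules.}
(a) Jacquet functors preserve stability \cite[Lemma~2.3]{Hi}.

\smallskip

(b) Let $Q$ be a parabolic subgroup with Levi factor $L$. Let $X(\cE,L)$ be the set of $g\in\wh{G}$ such that $Z(\wh{L})^{\Gm,0}\subseteq g\wh{H}g^{-1}$ and $g\cH g^{-1}\cap{}^LL$ maps onto $W_F$. For such a $g$, the pair $\cE_g:=(gsg^{-1},g\cH g^{-1}\cap{}^LL)$ is an endoscopic datum for $L$. Its group is a Levi factor $L_g$ of the parabolic subgroup $Q_g\subseteq H$ dual to $\cH\cap g^{-1}({}^LQ)g$. We give $\cE_g$ the restriction of $\Delta$ as transfer factor. By \cite[Theorem~5.6]{Hi} (see also \cite[Appendix~C]{Xu}), every stable $f$ satisfies
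\begin{equation}\label{Eq:hiraga}
r_Q\Tr_{\cE}(f)=\sum_{g\in\wh{L}\backslash X(\cE,L)/\wh{H}}\Tr_{\cE_g}(r_{Q_g}f).
\end{equation}
\end{Emp}

\begin{Emp}\label{E:Hs}
{\bf The groups $H_s$.}
(a) For $s\in\bT$, set $\cE_s:=(s,Z_{\wh{G}}(s)^0\cdot{}^LM)$, using any lift of $s$ to $Z(\wh{M})^{\Gm}$. We write $H_s$, $\Tr_s$ and $n(s)$ for the objects attached to $\cE_s$, and $\bT_{\el}$ for the finite set of $s$ with $\cE_s$ elliptic. If $s\neq1$, then $H_s$ has fewer roots than $G$. All inductions below are on the number of roots.

\smallskip

(b) The group $H_s$ has a Levi subgroup $M_s$ dual to ${}^LM$, and there is an isomorphism $\phi:M_s\simeq M$, canonical up to $M^{\mathrm{ad}}(F)$. After rescaling $\Delta$, we have $\Delta(\delta,\phi(\delta))=\omega(\delta)$ for a unitary character $\omega$ of $M_s(F)$. {\em We identify representations of $M_s(F)$ and $M(F)$ by $\tau\mapsto(\tau\otimes\omega)\circ\phi^{-1}$}, and write $M$ for $M_s$. On stable virtual characters, this identification is the transfer from $M_s$ to $M$.

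\smallskip

(c) Each $P\in\cP(M)$ determines a parabolic subgroup $P_s\subseteq H_s$ with Levi factor $M$. The Weyl group $W^{H_s}(M)$ is a subgroup of $W(M)=N_{\wh{G}}({}^LM)/\wh{M}$, and it fixes $s$. The factor $\Delta(\delta,\gm)$ is invariant under conjugation of $\delta$ in $H_s(F)$ and of $\gm$ in $G(F)$. Hence the two actions of $W^{H_s}(M)$ on stable virtual characters of $M(F)$ agree. For the same reason, if $g\in\Isom(\cE_s,\cE_{ws})$ is given by an element $w\in W(M)$, then
\begin{equation}\label{Eq:equiv}
r_{(wP)_{ws}}(g_*f)=w(r_{P_s}f).
\end{equation}
\end{Emp}

\begin{Emp}\label{E:types}
{\bf Types.}
(a) By a {\em descendant} of $G$ we mean a group obtained from $G$ by iterating the construction $H\mapsto H_s$. Taking $s$ generic in $Z(\wh{L})^{\Gm,0}$ shows that every Levi subgroup $L\supseteq M$ of a descendant is a descendant. The torus $\bT$ of a descendant $H$ is a quotient of that of $G$, and its set of weights $\Sigma^H$ is a subset of $\Sigma$. For example, $\Sigma^{H_s}=\{\al\in\Sigma\,|\,\al(s)=1\}$.

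\smallskip

(b) Let $R\subseteq\Sigma$. A supercuspidal representation $\si=\si_0\otimes\chi_{\nu}$ has {\em type $R$} if the following holds. Let $H$ be any descendant in which $M$ is a maximal proper Levi subgroup, and let $\la\in\fa$ be any element on which $\Sigma^H$ does not vanish. Then the representation of $H(F)$ induced from $\si_0\otimes\chi_{\la}$ is reducible if and only if $\al(\la)=1$ for some $\al\in R\cap\Sigma^H$.

\smallskip

(c) If a type exists, it is already determined by the Levi subgroups $H$ of $G$. In particular, it is preserved by the stabilizer $W_{\si_0}\subseteq W(M)$ of $\si_0$. If $\si$ has type $R$, then it has type $R\cap\Sigma^H$ with respect to every descendant $H$.
\end{Emp}

\section{Proof of the Main Theorem}

\begin{Emp}\label{E:x}
{\bf The vectors $x_P$ and $y_P$.}
(a) Let $\xi$ be a combination of supercuspidal characters of $M(F)$ which are unitary on $A_G(F)$, and let $P\in\cP(M)$. The linear form $f\mapsto\lan r_Pf,\xi\ran$ vanishes on all but finitely many elements of the basis of Section~\ref{E:pairing}(b). So there is a unique $x_P(\xi)\in\Theta_{\el}(G)$, linear in $\xi$, with
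\[
\lan f,x_P(\xi)\ran=\lan r_Pf,\xi\ran\quad\text{for all }f\in\Theta_{\el}(G).
\]
Set $y_P(\xi):=\st(x_P(\xi))$. For $s\in\bT_{\el}$ we have in the same way $y_{P_s}(\xi)\in\Theta_{\el}(H_s)$.

\smallskip

(b) Suppose that every irreducible tempered representation supported on $\si$ is a discrete series. Then $x_P(\si)=\sum_{\pi}[r_P\pi:\si]\,\pi$, where the sum is over these representations.
\end{Emp}

\begin{Emp}\label{E:data}
{\bf Jacquet data.} Let $\{\eta_P\}_{P\in\cP(M)}$ be a family of combinations of supercuspidal characters of $M(F)$. We say that $f\in\Theta_{\el}(G)$ {\em has Jacquet data} $\{\eta_P\}$ if the following two conditions hold.

\smallskip

(J1) Let $Q$ be a parabolic subgroup whose Levi factor $L$ satisfies $\dim A_L=\dim A_M$ but is not conjugate to $M$. Then $r_Qf$ vanishes on $L(F)^{\el}$.

\smallskip

(J2) For every $P\in\cP(M)$, we have $r_Pf=\sum_{w\in W(M)}w\,\eta_{w^{-1}P}$ on $M(F)^{\el}$.

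\smallskip

These conditions are linear in $(f,\{\eta_P\})$. The family need not be determined by $f$.
\end{Emp}

The next three propositions are proved in Sections~3--5.

\begin{Prop}\label{P:stab}
{\rm(a)} If $\xi$ is stable, then
\[
x_P(\xi)=\sum_{s\in\bT_{\el}}\frac{1}{n(s)}\Tr_s(y_{P_s}(\xi)).
\]
The term for $s=1$ is $y_P(\xi)$.

\smallskip

{\rm(b)} Let $s\in\bT_{\el}$, and let $f\in\Theta_{\el}(H_s)$ be stable with Jacquet data $\{\eta_Q\}$, where all $\eta_Q$ are stable. Then $\Tr_s(f)$ has Jacquet data $\{\eta_{P_s}\}_{P\in\cP(M)}$.
\end{Prop}

\begin{Prop}\label{P:types}
{\rm(a)} Every generic supercuspidal representation of $M(F)$ has a type.

\smallskip

{\rm(b)} If $\si$ has type $R$, then $R$ is the root system of a connected reductive group $C$ with maximal torus $\bT$ and Weyl group $W(R)\subseteq W_{\si_0}$. The corresponding group for $H_s$ is the quotient of $Z_C(s)^0$ by the central subgroup $Z(\wh{H}_s)^{\Gm}/Z(\wh{G})^{\Gm}$.

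\smallskip

{\rm(c)} In a stable combination of supercuspidal characters of $M(F)$, the sum of the terms of type $R$ and exponent $\nu$ is stable.
\end{Prop}

\begin{Prop}\label{P:hecke}
Let $\si$ have type $R$ and exponent $\nu$.

\smallskip

{\rm(a)} If $\nu$ is not neutral, then no tempered representation is supported on $\si$. If $\nu$ is not distinguished, then no discrete series is supported on $\si$. If $\nu$ is distinguished, then every irreducible tempered representation supported on $\si$ is a discrete series.

\smallskip

{\rm(b)} Let $\nu$ be distinguished. The functions $m_{\rho}$, for $\rho$ of Springer type, are linearly independent. There are non-zero sums of discrete series $\Pi_{\rho}(\si)$ with the properties stated in Section~\ref{E:ds}(b), and $\Pi_{\rho}(\si)$ has Jacquet data $\{|W_{\nu}|^{-1}m_{\rho}(P)\,\si\}_P$.
\end{Prop}

\begin{Emp}\label{E:classes}
{\bf Conjugacy classes in $S$.} Let $\nu$ be distinguished.

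\smallskip

(a) For $s\in\bT$, set $C_s:=Z_C(s)^0$. Let $W_{\nu,s}$ be the Weyl group of the connected group $C_{\nu,s}:=C_{\nu}\cap C_s$. Let $\bT_N$ be the set of $s$ for which $\Lie C_s$ contains a triple $(N_s,2\nu,N_s^-)$.

\smallskip

(b) Set $\fc_1:=\{X\in\fc\,|\,[\nu,X]=X\}$. The elements of $\fc_1$ which belong to a triple with neutral element $2\nu$ form the open $C_{\nu}$-orbit $\mathcal{O}$, and $S$ is the stabilizer of $N\in\mathcal{O}$. So for $s\in\bT_N$ the pair $(N_s,s)$ is $C_{\nu}$-conjugate to a pair $(N,z_s)$ with $z_s\in S$.

\smallskip

(c) For $s\in\bT_N$, the stabilizer $S_s$ of $N_s$ in $C_{\nu,s}$ is finite and contains $Z(\wh{H}_s)^{\Gm}/Z(\wh{G})^{\Gm}$. Hence $s\in\bT_{\el}$, and $\nu$ is distinguished for $H_s$. For $H_s$, the analog of $S$ has order $|S_s|/n(s)$, and the analog of $W_{\nu}$ is $W_{\nu,s}$. We write $e_s(P)$ for the number $e(P_s,1)$ computed for $H_s$.

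\smallskip

(d) We call $P\in\cP(M)$ {\em dominant} if $\nu$ lies in the closure of its chamber. In that case $\fc_1\subseteq\fb_P$, so $\cB(P)$ is the whole flag variety of $C_{\nu}$. Thus $e(P,1)=m_1(P)=|W_{\nu}|$, and likewise $e_s(P)=|W_{\nu,s}|$.
\end{Emp}

\begin{Lem}\label{L:classes}
{\rm(a)} The map $s\mapsto z_s$ induces a bijection from $\bT_N/W_{\nu}$ to the set of conjugacy classes of $S$, and
\[
|Z_S(z_s)|=|S_s|\cdot|\Stab_{W_{\nu}}(s)|/|W_{\nu,s}|.
\]
Consequently, every class function $h$ on $S$ satisfies
\begin{equation}\label{Eq:class}
\frac{1}{|S|}\sum_{z\in S}h(z)=\sum_{s\in\bT_N}\frac{|W_{\nu,s}|}{|W_{\nu}|\,|S_s|}\,h(z_s).
\end{equation}

{\rm(b)} For $s\in\bT_N$ and $u\in W_{\nu}$ we have $e_s(uP)=e_{u^{-1}s}(P)$, and
\[
e(P,z_s)=\frac{1}{|W_{\nu,s}|}\sum_{u\in W_{\nu}}e_s(uP).
\]
\end{Lem}

\begin{proof}
(a) Conjugacy classes of $S$ correspond to $C_{\nu}$-orbits of pairs $(X,z)$, where $X\in\mathcal{O}$ and $z\in C_{\nu}$ fixes $X$. Such a $z$ has finite order, so it is conjugate to an element $s\in\bT$, unique up to $W_{\nu}$. A triple is determined by its first two members. Hence $s$ fixes a point of $\mathcal{O}$ if and only if $s\in\bT_N$.

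If $X\in\mathcal{O}$ is fixed by $s$, then taking $s$-invariants in $[\Lie C_{\nu},X]=\fc_1$ shows that the orbit $C_{\nu,s}\cdot X$ is open in the vector space $\fc_1^s$. So $\mathcal{O}^s$ is a single $C_{\nu,s}$-orbit, and the bijection follows. It follows too that the stabilizer of $N_s$ in $Z_{C_{\nu}}(s)$ meets every connected component of that group. There are $|\Stab_{W_{\nu}}(s)|/|W_{\nu,s}|$ components, which gives the order of $Z_S(z_s)$. Formula \eqref{Eq:class} follows by summing $h/|Z_S|$ over conjugacy classes.

\smallskip

(b) The first equality is obtained by conjugating by $u$. For the second, replace $(N,z_s)$ by $(N_s,s)$. The fixed locus of $s$ in $C_{\nu}\cdot\fb_P$ is the disjoint union of the orbits $C_{\nu,s}\cdot\fb_{uP}$, with $u\in W_{\nu,s}\backslash W_{\nu}$. Intersection with $\Lie C_s$ identifies each of them with the corresponding orbit for $C_s$, and it preserves the condition $N_s\in\fb$.
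\end{proof}

\begin{Emp}
\begin{proof}[Proof of Theorem~\ref{T:main}]
We omit $\xi$ from the notation. We prove the theorem by induction, with (c) replaced by the stronger assertion

\smallskip

(c$'$) $\Theta^G_z$ has Jacquet data $\{|W_{\nu}|^{-1}e(P',z)\,\xi\}_{P'}$.

\smallskip

\noindent
In Step~3 we will define $\Theta_1^G$ to be $(|S|/|W_{\nu}|)\,y_{P_0}$ for a dominant $P_0$, and show that
\begin{equation}\label{Eq:y}
y_P=\frac{e(P,1)}{|S|}\,\Theta_1^G\quad\text{for all }P\in\cP(M).
\end{equation}
Formula \eqref{Eq:y} is also part of the induction hypothesis.

\smallskip

{\bf Step 1.} Let $s\in\bT_N$, $s\neq1$. Then $\Theta_1^{H_s}$ is defined by induction, and we set
\[
\Theta^G_{z_s}:=\Tr_s(\Theta_1^{H_s}).
\]
This depends only on the class of $z_s$. Indeed, each $u\in W_{\nu}$ fixes $\xi$. So by \eqref{Eq:equiv}, the isomorphism $\cE_s\simeq\cE_{us}$ given by $u$ carries $y_{P_s}$ to $y_{(uP)_{us}}$. Hence it carries $\Theta_1^{H_s}$ to $\Theta_1^{H_{us}}$.

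By induction and Proposition~\ref{P:stab}(b), the element $\Theta^G_{z_s}$ has Jacquet data $\{|W_{\nu,s}|^{-1}e_s(P')\,\xi\}_{P'}$. Since $W_{\nu}$ fixes $\xi$, the sum in (J2) does not change if we average the function $e_s$ over $W_{\nu}$. By Lemma~\ref{L:classes}(b), this gives (c$'$) for $z\neq1$.

\smallskip

{\bf Step 2.} If $s\in\bT_{\el}\smallsetminus\bT_N$, then $y_{P_s}=0$ by Proposition~\ref{P:hecke}(a) for $H_s$. If $s\in\bT_N\smallsetminus\{1\}$, then \eqref{Eq:y} for $H_s$ reads $n(s)^{-1}y_{P_s}=|S_s|^{-1}e_s(P)\,\Theta_1^{H_s}$. So Proposition~\ref{P:stab}(a) becomes
\[
x_P-y_P=\sum_{s\in\bT_N\smallsetminus\{1\}}\frac{e_s(P)}{|S_s|}\,\Theta^G_{z_s}.
\]
In this sum we may replace $e_s(P)$ by its average over the $W_{\nu}$-orbit of $s$. By Lemma~\ref{L:classes}(b), that average is $e(P,z_s)|W_{\nu,s}|/|W_{\nu}|$. Now \eqref{Eq:class} gives
\begin{equation}\label{Eq:xy}
x_P-y_P=\frac{1}{|S|}\sum_{z\neq1}e(P,z)\,\Theta^G_z.
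\end{equation}

{\bf Step 3.} By Proposition~\ref{P:hecke} and Section~\ref{E:x}(b),
\begin{equation}\label{Eq:xhecke}
x_P=\sum_{\rho}m_{\rho}(P)\sum_{\si}\xi_{\si}\Pi_{\rho}(\si).
\end{equation}
The numbers $e(P,z)$ are integers, so $\sum_{\rho}m_{\rho}(P)m_{\rho}(P')=|S|^{-1}\sum_ze(P,z)e(P',z)$. Therefore $x_P$ has Jacquet data
\[
\Big\{\frac{1}{|S|\,|W_{\nu}|}\sum_{z\in S}e(P,z)\,e(P',z)\,\xi\Big\}_{P'}.
\]
By Step~1, the right-hand side of \eqref{Eq:xy} accounts for exactly the terms with $z\neq1$. Hence $y_P$ has Jacquet data
\[
\Big\{\frac{e(P,1)\,e(P',1)}{|S|\,|W_{\nu}|}\,\xi\Big\}_{P'}.
\]

Choose a dominant $P_0$, and set $\Theta^G_1:=(|S|/|W_{\nu}|)\,y_{P_0}$. This element is stable and satisfies (c$'$), which completes (a) and (c). The difference $d$ of the two sides of \eqref{Eq:y} is stable and has zero Jacquet data. So $\lan d,y_{P'}\ran=\lan r_{P'}d,\xi\ran=0$ for all $P'$. As $d$ is a linear combination of the $y_{P'}$, it vanishes. This proves \eqref{Eq:y}, and pairing it with a stable $f$ gives (d).

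\smallskip

{\bf Step 4.} Set $\Pi_{\rho}(\xi):=|S|^{-1}\sum_{z}\ov{\tr\rho(z)}\,\Theta^G_z$, so that $\Theta^G_z=\sum_{\rho}\tr\rho(z)\,\Pi_{\rho}(\xi)$. By \eqref{Eq:y} and \eqref{Eq:xy},
\[
x_P=\frac{1}{|S|}\sum_{z\in S}e(P,z)\,\Theta_z^G=\sum_{\rho}m_{\rho}(P)\,\Pi_{\rho}(\xi).
\]
Comparing with \eqref{Eq:xhecke} and using the linear independence of the non-zero $m_{\rho}$, we get (b).

\smallskip

{\bf Step 5.} It remains to prove (e). Let $s,t\in\bT_N$, and let $P$ be dominant. By \eqref{Eq:ar2} and part~(d) for $H_s$,
\[
\lan\Theta^G_{z_t},\Theta^G_{z_s}\ran=n(s)\sum_{g}\lan g_*\Theta_1^{H_t},\Theta_1^{H_s}\ran=\frac{|S_s|}{|W_{\nu,s}|}\sum_{g}\lan r_{P_s}(g_*\Theta_1^{H_t}),\xi\ran,
\]
where $g$ runs over $\Isom(\cE_t,\cE_s)$. By (J1), only those $g$ contribute which take the conjugacy class of $M$ in $H_t$ to its conjugacy class in $H_s$. They are represented by the elements $w\in W(M)$ with $wt=s$, taken modulo $W^{H_t}(M)$. By \eqref{Eq:equiv} and (J2), the last sum equals
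\[
\frac{1}{|W_{\nu,t}|}\sum_{w\in W(M),\,wt=s}e_t(w^{-1}P)\,\lan w\xi,\xi\ran.
\]
Under the assumption of (e), only $w\in W_{\nu}$ contribute. For these $w\xi=\xi$, and $w^{-1}P$ is dominant. So the sum is $\lan\xi,\xi\ran\cdot\#\{w\in W_{\nu}\,|\,wt=s\}$. By Lemma~\ref{L:classes}(a), the product $\lan\Theta^G_{z'},\Theta^G_z\ran$ equals $|Z_S(z)|\lan\xi,\xi\ran$ if $z$ and $z'$ are conjugate, and is zero otherwise. Now (e) follows from the orthogonality relations for $S$.
\end{proof}
\end{Emp}

\begin{Emp}
\begin{proof}[Proof of Corollary~\ref{C:main}]
By Propositions~\ref{P:types}(a) and \ref{P:hecke}(a), the representation $\si$ has a type $R$, and its exponent $\nu$ is distinguished. Write $\st(\si)=\xi+\xi'$, where $\xi$ collects the terms of type $R$. By Proposition~\ref{P:types}(c), both summands are stable. So $\lan\xi',\xi'\ran=\lan\st(\si),\xi'\ran=\lan\si,\xi'\ran=0$, and $\st(\si)=\xi$.

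If $f$ is stable, then so is $r_Pf$, and $\lan r_Pf,\si\ran=\lan r_Pf,\xi\ran$ by Section~\ref{E:pairing}(c). Hence $y_P(\si)=y_P(\xi)$. By \eqref{Eq:y}, this means that
\[
\sum_{\rho}m_{\rho}(P)\,\st(\Pi_{\rho}(\si))=\sum_{\rho}m_{\rho}(P)\,\frac{\dim\rho}{|S|}\,\Theta_1^G(\xi)
\]
for all $P$. Thus $\st(\Pi_{\rho}(\si))=(\dim\rho/|S|)\,\Theta_1^G(\xi)$.

The stable projection of a positive combination of discrete series, such as $\si$ or $\Pi_{\rho}(\si)$, is non-zero. Indeed, the constant term of its local character expansion is a non-zero multiple of the corresponding sum of formal degrees (see \cite[\S9]{Sh}). The other terms are homogeneous of negative degree, so averaging over stable classes does not change the constant term.

Finally, let $W_{\si}=W_{\nu}$. The statement about $[f:\Pi_{\rho}(\si)]$ follows from Section~\ref{E:pairing}(b). For dominant $P$ we have $[r_P\Pi_1(\si):\si]=|W_{\nu}|=[r_P\Ind_P\si:\si]$. So $\Pi_1(\si)$ is the only irreducible representation which can embed in $\Ind_P\si$. It is generic by Lemma~\ref{L:generic}(a) below.
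\end{proof}
\end{Emp}

\section{Proof of Proposition~\ref{P:stab}}

\begin{Emp}
{\bf Proof of part (a).}
(i) Let $\cE=(t,\cH)$ be an elliptic datum, and let $f\in\Theta_{\el}(H)$ be stable. By \eqref{Eq:hiraga},
\[
\lan f,\Tr_{\cE}^*x_P(\xi)\ran=\lan r_P\Tr_{\cE}(f),\xi\ran=\sum_{g\in\wh{M}\backslash X(\cE,M)/\wh{H}}\lan\Tr_{\cE_g}(r_{P_g}f),\xi\ran.
\]

(ii) Let $\gm\in M(F)^{\el}$ have centralizer $T$. The conjugacy classes in the stable class of $\gm$ in $M$ are indexed by $\ker[H^1(F,T)\to H^1(F,M)]$. The dual of this group is the finite group $\wh{T}^{\Gm}/Z(\wh{M})^{\Gm}$. On the stable class, each transfer factor $\Delta(\delta,\cdot)$ of $\cE_g$ is a multiple of the character defined by an $\wh{M}$-conjugate of $gtg^{-1}$. Since $\xi$ is constant there, the term of $g$ in (i) vanishes unless $gtg^{-1}\in Z(\wh{M})^{\Gm}$.

\smallskip

(iii) Suppose that $gtg^{-1}\in Z(\wh{M})^{\Gm}$, and let $s\in\bT$ be its image. Then $g\cH g^{-1}$ contains $\wh{M}$, hence ${}^LM$. So $g\in\Isom(\cE,\cE_s)$ and $\wh{M}g\wh{H}=g\wh{H}$. Conversely, every element of $\Isom(\cE,\cE_s)$ arises in this way. The corresponding term is $\lan r_{P_s}(g_*f),\xi\ran=\lan g_*f,y_{P_s}(\xi)\ran$. Therefore
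\[
\Tr_{\cE}^*x_P(\xi)=\sum_{s\in\bT_{\el}}\ \sum_{g\in\Isom(\cE,\cE_s)}g_*^{-1}y_{P_s}(\xi).
\]

(iv) Applying $\Tr_{\cE}$, we obtain $|\Isom(\cE,\cE)|$ times the sum of $\Tr_s(y_{P_s}(\xi))$ over those $s$ with $\cE_s\simeq\cE$. The assertion now follows from \eqref{Eq:ar1}.\qed
\end{Emp}

\begin{Emp}
{\bf Proof of part (b).}
(i) Let $Q$ be a parabolic subgroup whose Levi factor $L$ has $\dim A_L=\dim A_M$. Restrict \eqref{Eq:hiraga} for $\cE=\cE_s$ to $L(F)^{\el}$. The term of $g$ vanishes unless $\cE_g$ is elliptic for $L$. In that case $\dim A_{L_g}=\dim A_M$, and the term only involves the values of $r_{Q_g}f$ on $L_g(F)^{\el}$. By (J1) for $f$, it vanishes unless $L_g$ is conjugate to $M$ in $H_s$.

\smallskip

(ii) In the remaining case we can multiply $g$ by an element of $\wh{H}_s$ so that $\cH\cap g^{-1}({}^LL)g={}^LM$. Ellipticity of $\cE_g$ then says that $g^{-1}Z(\wh{L})^{\Gm,0}g=Z(\wh{M})^{\Gm,0}$. Taking centralizers in ${}^LG$ gives $g^{-1}({}^LL)g={}^LM$. So $L$ is conjugate to $M$, which proves (J1).

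\smallskip

(iii) Now let $L=M$ and $Q=P$. By (ii), the double cosets which contribute are indexed by $w\in W(M)/W^{H_s}(M)$. By \eqref{Eq:equiv} and (J2) for $f$, the term of $w$ is
\[
w\,(r_{(w^{-1}P)_s}f)=\sum_{u\in W^{H_s}(M)}wu\,\eta_{(u^{-1}w^{-1}P)_s}.
\]
Here we used Section~\ref{E:Hs}(c) and the stability of the $\eta$'s. Summing over $w$ gives (J2).\qed
\end{Emp}

\section{Proof of Proposition~\ref{P:types}}

\begin{Emp}\label{E:rankone}
{\bf Rank one.} Let $M$ be a maximal proper Levi subgroup of $G$, and let $\si_0$ be a unitary supercuspidal representation of $M(F)$.

\smallskip

(a) The following is due to Harish-Chandra and Silberger (see \cite[\S5.4]{Si1} and \cite{Si2}). The representation induced from $\si_0\otimes\chi_{\la}$ is reducible for some non-zero $\la\in\fa$ if and only if the $\mu$-function vanishes at $\si_0$. In that case $W(M)$ has order two and fixes $\si_0$. The element $\la$ is then unique up to sign, and $\pm\la$ are the real poles of $\mu$.

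\smallskip

(b) In the reducible case, let $P$ be such that $\la$ lies in its chamber. The induced representation has two constituents. One is a discrete series $\pi$ with $r_P\pi=\si_0\otimes\chi_{\la}$. The other is the Langlands quotient, which is not tempered.

\smallskip

(c) Let $\si_0$ be generic. For $\al\in\Sigma$, let $r_{\al}$ be the representation of ${}^LM$ on the $\al$-weight space of $\Lie\wh{G}$. By \cite[Corollary~7.6 and Theorem~8.1]{Sh}, reducibility occurs at $\la\ne0$ if and only if $\al(\la)=1$ for some $\al$ such that $L(\,\cdot\,,\si_0,r_{\al})$ has a pole at $0$. Moreover, the Langlands quotient is then not generic.
\end{Emp}

\begin{Emp}
{\bf Proof of part (a).} Each $\al\in\Sigma$ belongs to $\Sigma^L$ for a unique Levi subgroup $L\subseteq G$ in which $M$ is maximal. Let $R$ be the set of $\al$ for which the $L$-function of $\si_0$ and $r_{\al}$, defined by means of $L$, has a pole at $0$. By Section~\ref{E:rankone}(c), it suffices to know that any descendant $H$ with $M$ maximal and $\al\in\Sigma^H$ gives the same $L$-function.

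This is the independence of Shahidi's factors of the ambient group; it is contained in the uniqueness part of \cite[Theorem~3.5]{Sh} (compare \cite[Proposition~4.1]{Sh}). We recall the reason. The $L$-function is read off from the $\gamma$-factor. For $H$, the representation $r_{\al}$ gets composed with the $L$-embedding, and the twist by $\omega$ in Section~\ref{E:Hs}(b) compensates for this. Globalize the groups over a number field, and embed $\si_0$ in a globally generic cuspidal representation whose other finite components lie in the principal series \cite[Proposition~5.1]{Sh}. Both families of $\gamma$-factors appear in the functional equation of the same partial $L$-function. At all other places, both equal the Artin factors. Hence they agree for $\si_0$.\qed
\end{Emp}

\begin{Emp}
{\bf Proof of part (b).} By Section~\ref{E:rankone}(a), the set $R$ is symmetric and reduced. Also, for each $\al\in R$ the group $W_{\si_0}$ contains the reflection $w_{\al}$ of $\fa$ in the hyperplane $\al=0$. By Section~\ref{E:types}(c), it preserves $R$.

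Let $s\in\bT$ satisfy $\al(s)=1$. Then $\al$ lies in the type of $\si$ for $H_s$. So $W^{H_s}(M)$ contains a reflection in the same hyperplane. As the finite group $W(M)$ acts faithfully on $\fa$, this reflection is $w_{\al}$. Therefore $w_{\al}$ fixes $s$.

We have shown that $w_{\al}$ is trivial on $\ker\al\subseteq\bT$. Hence $s\cdot w_{\al}(s)^{-1}=\al^{\vee}(\al(s))$ for a cocharacter $\al^{\vee}\in X_*(\bT)$. The $\al$ and $\al^{\vee}$ form a reduced root datum, which defines $C$. The last assertion holds because the type for $H_s$ is $\{\al\in R\,|\,\al(s)=1\}$.\qed
\end{Emp}

\begin{Lem}\label{L:red}
Let $M$ be a maximal proper Levi subgroup of $G$. Let $\xi$ be a stable combination of supercuspidal characters of $M(F)$ of exponent $\nu\neq0$. Let $\xi^{\mathrm{red}}$ be the sum of those terms of $\xi$ whose induction to $G(F)$ is reducible. Then $\xi^{\mathrm{red}}$ is stable.
\end{Lem}

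\begin{proof}
Write $\cP(M)=\{P,\ov{P}\}$, with $\nu$ in the chamber of $P$, and write Jacquet data as pairs $(\eta_P,\eta_{\ov{P}})$. We prove the lemma by induction, together with the assertion that $y_P(\xi)$ has Jacquet data $(\eta,0)$ for some stable $\eta$.

By Sections~\ref{E:x}(b) and \ref{E:rankone}(b), the vector $x_P(\xi)$ has Jacquet data $(\xi^{\mathrm{red}},0)$. For $s\in\bT_{\el}\smallsetminus\{1\}$, the Levi subgroup $M$ is maximal in $H_s$. So by induction $y_{P_s}(\xi)$ has Jacquet data $(\eta_s,0)$ with $\eta_s$ stable. By Proposition~\ref{P:stab}, the vector $y_P(\xi)$ has Jacquet data $(\eta,0)$, where
\[
\eta=\xi^{\mathrm{red}}-\sum_{s\neq1}n(s)^{-1}\eta_s.
\]
By (J2), $\eta$ agrees on $M(F)^{\el}$ with the stable virtual character $r_Py_P(\xi)$. Since $\eta$ is a combination of supercuspidal characters, it is stable by Section~\ref{E:pairing}(c). Hence so is $\xi^{\mathrm{red}}$.
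\end{proof}

\begin{Emp}
{\bf Proof of part (c).} Decomposition according to the action of $A_M(F)$ preserves stability, and so does twisting by $\chi_{\la}$. So we may assume that all constituents are unitary. Let $H$ and $\la$ be as in Section~\ref{E:types}(b). Apply Lemma~\ref{L:red} to $H$, after a twist by a character of $H(F)$. It shows that keeping only those $\si_0$ for which $\si_0\otimes\chi_{\la}$ induces reducibly to $H(F)$ preserves stability. So does discarding them. There are finitely many constituents, so the part of type $R$ is obtained by finitely many such operations.\qed
\end{Emp}

\section{Proof of Proposition~\ref{P:hecke}}

\begin{Emp}\label{E:graded}
{\bf Graded Hecke algebras.} Let $\bH_0$ be the graded Hecke algebra of $(\fa,R)$, with a positive system $R^+$ and all parameters equal to $1$. For a module $X$, we write $X(\la)$ for the generalized weight space of $\la\in\fa$. For $P\in\cP(M)$, let $u_P\in W(R)$ be the element with $u_P(R_P)=R^+$.

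\smallskip

(a) An irreducible module with central character $W(R)\nu$ is called tempered if its weights lie in the closed cone spanned by the positive coroots. It is called discrete if they lie in the interior of this cone in $\fa$. By \cite[Theorems~7.12, 8.2 and 8.3]{KL} and \cite[Theorems~1.21 and 1.22]{Lu}, such tempered modules exist only if $\nu$ is neutral, and such discrete modules exist only if $\nu$ is distinguished.

\smallskip

(b) Let $\nu$ be distinguished. By the same references, all these tempered modules are discrete. They are the non-zero multiplicity spaces $X_{\rho}$, $\rho\in\Irr(S)$, in the homology of the variety of Borel subalgebras containing $\nu$ and $N$. These are irreducible and distinct. The homology lives in even degrees, and the weight $u_P\nu$ corresponds to the open and closed subvariety $\cB(P)$ (see \cite[\S5]{Re}). So the Lefschetz formula gives
\[
\dim X_{\rho}(u_P\nu)=m_{\rho}(P).
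\]

(c) The weight multiplicity functions of distinct irreducible $\bH_0$-modules are linearly independent \cite[Theorem~5.5]{EM}. Hence so are the non-zero $m_{\rho}$.
\end{Emp}

\begin{Emp}\label{E:solleveld}
{\bf Reduction to Hecke algebras.} We use \cite[Theorem~B]{So1}. Write $W_{\si_0}=W(R)\rtimes\Omega$, where $\Omega$ is the stabilizer of $R^+$. Consider the finite length representations of $G(F)$ supported on the twists $\si_0\otimes\chi_{\la}$, $\la\in\fa$. They form a category equivalent, by $\pi\mapsto V_{\pi}$, to that of finite-dimensional modules with weights in $\fa$ over a twisted crossed product
\[
\bH=\bH_0\rtimes\mathbb{C}[\Omega,\natural].
\]
(We suppress the polynomial variables coming from $A_G$, which play no role for irreducible objects.) The equivalence is compatible with Jacquet functors. So for a suitable $P^+\in\cP(M)$ with $R_{P^+}=R^+$, we have
\[
[r_{P^+}\pi:\si_0\otimes\chi_{\la}]=\dim V_{\pi}(\la).
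\]

In \cite{So1}, the roots are given by the zeros of the rank one $\mu$-functions at $\si_0$, and the parameters by their real poles. By Section~\ref{E:rankone}(a), rescaling the roots so that all parameters become $1$ produces exactly $R$. For generic $\si$, the equality of the parameters was noted in \cite{So2}.
\end{Emp}

\begin{Lem}\label{L:weights}
For every $P\in\cP(M)$, we have $[r_P\pi:\si]=\dim V_{\pi}(u_P\nu)$.
\end{Lem}

\begin{proof}
Set $\si':=\si_0\otimes\chi_{u_P\nu}$. Since $u_P$ fixes $\si_0$, we have $[r_P\pi:\si]=[r_{u_PP}\pi:\si']$. So it suffices to show that $[r_{P'}\pi:\si']$ depends only on $R_{P'}$. For this it is enough to compare adjacent $P',P''$ whose common wall is not a wall of $R$. Let $L\supset M$ be the corresponding Levi subgroup. By transitivity, we have to check that
\[
[r_{P'\cap L}\tau:\si']=[r_{P''\cap L}\tau:\si']
\]
for every irreducible representation $\tau$ of $L(F)$ supported on $\si'$.

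If $\si'$ induces irreducibly to $L(F)$, both sides equal the order of the stabilizer of $\si'$ in $W^L(M)$. Otherwise, since $R\cap\Sigma^L=\emptyset$, the representation $\si'$ is unitary up to a character of $L(F)$. Reducibility then forces $W^L(M)$ to contain a non-trivial element fixing $\si'$. That element interchanges $P'\cap L$ and $P''\cap L$.
\end{proof}

\begin{Emp}
{\bf Proof of part (a).} Let $\pi$ be irreducible and supported on $\si$. Fix a $W(M)$-invariant inner product on $\fa$. By Casselman's criterion, $\pi$ is tempered (resp. discrete) if and only if the following holds for every $P$ with $[r_P\pi:\si]\neq0$: we have $(\nu,v)\geq0$ (resp. $(\nu,v)>0$) for all non-zero $v$ in the closed chamber of $P$.

By Lemma~\ref{L:weights}, the multiplicity depends only on $R_P$. The closed chambers of the $P$ with given $R_P$ cover the closed Weyl chamber of $R_P$. So $\pi$ is tempered (resp. discrete) if and only if the $\bH_0$-constituents of $V_{\pi}$ with central character $W(R)\nu$ are. Now apply Section~\ref{E:graded}.\qed
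\end{Emp}

\begin{Emp}
{\bf Proof of part (b).}
(i) By Clifford theory, irreducible $\bH$-modules are semisimple over $\bH_0$. The module $\bH\otimes_{\bH_0}X_{\rho}$ is semisimple, and its restriction to $\bH_0$ is the sum of the twists $\omega X_{\rho}$, $\omega\in\Omega$, all of which are discrete. Let $\Pi_{\rho}(\si)$ be the corresponding sum of discrete series. By Frobenius reciprocity,
\[
\Pi_{\rho}(\si)=\sum_{\pi}[V_{\pi}|_{\bH_0}:X_{\rho}]\,\pi.
\]
Together with Lemma~\ref{L:weights} and Section~\ref{E:graded}(b), this gives the identity of Section~\ref{E:ds}(b). Uniqueness follows from Section~\ref{E:graded}(c).

\smallskip

(ii) If $W_{\si}=W_{\nu}$, then no non-trivial element of $\Omega$ preserves the orbit $W(R)\nu$. So the induced modules are irreducible and distinct.

\smallskip

(iii) Condition (J1) for $\Pi_{\rho}(\si)$ is clear from its supercuspidal support. Both sides of (J2) are equivariant for $W(M)$, so it suffices to compare the multiplicities of $\si$. By Lemma~\ref{L:weights},
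\[
[r_P\Pi_{\rho}(\si):\si]=\sum_{\omega\in\Omega}\dim X_{\rho}(\omega^{-1}u_P\nu).
\]
For $w\in W_{\si}$, write $u_Pw=\omega u$ with $\omega\in\Omega$ and $u\in W(R)$. Then $u=u_{w^{-1}P}$ and $\omega^{-1}u_P\nu=u\nu$. So the term of $\omega$ is $m_{\rho}(w^{-1}P)$. Each $\omega$ with $\omega^{-1}u_P\nu\in W(R)\nu$ arises from exactly $|W_{\nu}|$ elements $w$, and the other $\omega$ contribute zero. The sum is therefore $|W_{\nu}|^{-1}\sum_{w\in W_{\si}}m_{\rho}(w^{-1}P)$, as required.\qed
\end{Emp}

\section{Generic constituents, and proof of Theorem~\ref{T:generic}}

\begin{Emp}
{\bf Notation.} We regard the exponents for all Levi subgroups containing a fixed minimal one as vectors in a single Euclidean space, with a Weyl-invariant norm. An exponent $\nu$ determines a parabolic subgroup $Q$ with Levi factor $L$. The roots of $L$ are those orthogonal to $\nu$, and $\nu$ lies in the open chamber of $Q$. The dominant $P\in\cP(M)$ are those contained in $Q$.
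\end{Emp}

Part (a) of the next lemma is an easy case of generalized injectivity \cite{CS,So2}. We include the argument.

\begin{Lem}\label{L:generic}
Let $\si=\si_0\otimes\chi_{\nu}$ be a supercuspidal representation of $M(F)$.

\smallskip

{\rm(a)} A generic irreducible representation supported on $\si$ embeds in $\Ind_P\si$ for some dominant $P$.

\smallskip

{\rm(b)} Let $\tau$ be a generic irreducible representation of $L(F)$ supported on $\si$. Then every irreducible $\pi$ with $[r_Q\pi:\tau]\neq0$ is generic.
\end{Lem}

\begin{proof}
(a) The representation embeds in $\Ind_P\si$ for some $P\in\cP(M)$. If $P$ is not dominant, then some wall of its chamber strictly separates the chamber from $\nu$. Let $P'$ be the parabolic subgroup on the other side of that wall.

In the corresponding rank one Levi subgroup, there is a non-zero map between the two induced representations. By Section~\ref{E:rankone}, its kernel is zero or the non-generic Langlands quotient. Inducing it, we get a map $\Ind_P\si\to\Ind_{P'}\si$ whose kernel has no generic constituent \cite{Ro}. So our representation embeds in $\Ind_{P'}\si$. After finitely many steps we reach a dominant parabolic subgroup.

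\smallskip

(b) Let $P$ be dominant. The induction $I$ of $\si$ to $L(F)$ is unitary up to a twist, hence semisimple, and it does not depend on $P$. Choose a Whittaker datum $\mathfrak{w}$ of $G$ such that $\tau$ is generic for the corresponding datum of $L$. By \cite{Ro}, $\tau$ is the only summand of $I$ with this property, it occurs once, and $\Ind_P\si=\Ind_QI$ has a $\mathfrak{w}$-generic constituent $\pi'$. By (a), $\pi'$ embeds in $\Ind_QI$, hence in $\Ind_Q\tau$. So $[r_Q\pi':\tau]\neq0$.

By the geometric lemma, $r_Q\Ind_P\si$ is a sum of representations of $L(F)$ induced from Weyl conjugates $w\si$. Such a term can contain $\tau$ only if $w\nu=\nu$, that is, only if $w$ lies in the Weyl group of $L$. That leaves the single term $I$. So $[r_Q\Ind_P\si:\tau]=1$. Since $\pi$ is supported on $\si$, it is a constituent of $\Ind_P\si$, and therefore $\pi=\pi'$.
\end{proof}

\begin{Emp}
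\begin{proof}[Proof of Theorem~\ref{T:generic}]
Stable virtual characters are invariant under $G^{\mathrm{ad}}(F)$, which permutes the Whittaker data transitively. So it suffices to find one generic constituent of $f$.

\smallskip

{\bf Step 1.} Among the supercuspidal supports of the constituents of $f$, choose one whose exponent $\nu$ has maximal norm. Among these, choose one whose Levi subgroup $M$ has minimal dimension. If $\nu=0$, then all constituents of $f$ are supercuspidal, and the assumption for $L=G$ applies. Otherwise $M\subseteq L\neq G$.

For $P\in\cP(M)$, let $f_P$ be the part of $r_Pf$ on which $A_M(F)$ acts with absolute value $\chi_{\nu}$. Define the part $f_Q$ of $r_Qf$ in the same way. These virtual characters are stable and have non-negative coefficients.

Let $\nu'$ be the exponent of the supercuspidal support of one of their constituents. Then $\nu$ is an orthogonal projection of $\nu'$, so $\nu'=\nu$ by maximality. Thus $f_P\otimes\chi_{-\nu}$ and $f_Q\otimes\chi_{-\nu}$ have no monodromy. By the minimality of $M$, all constituents of $f_P$ are supercuspidal.

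\smallskip

{\bf Step 2.} Since $f$ is positive, we have $f_{P_1}\neq0$ for some $P_1\in\cP(M)$. By the assumption for $M$, the virtual character $f_{P_1}$ has a generic constituent. This constituent has a type $R$ by Proposition~\ref{P:types}(a), and $\nu$ is distinguished for $R$ by Proposition~\ref{P:hecke}(a). Let $\xi$ be the part of $f_{P_1}$ of type $R$. It is stable by Proposition~\ref{P:types}(c), and $\lan r_{P_1}f,\xi\ran=\lan\xi,\xi\ran\neq0$.

By Theorem~\ref{T:main}(d), we get $\lan f,\Theta_1^G(\xi)\ran\neq0$. Applying the same formula to a dominant $P$, for which $e(P,1)=|W_{\nu}|$, we find that $f_P\neq0$. As $P\subseteq Q$, it follows that $f_Q\neq0$.

\smallskip

{\bf Step 3.} By the assumption for $L$, the virtual character $f_Q$ has a generic constituent $\tau$. Its supercuspidal support has exponent $\nu$ by Step~1. Some constituent $\pi$ of $f$ satisfies $[r_Q\pi:\tau]\neq0$, and $\pi$ is generic by Lemma~\ref{L:generic}(b).
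\end{proof}
\end{Emp}

\end{document}
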